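\documentclass[10pt,conference,onecolumn]{IEEEtran}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\id}{\mathsf{e}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\ep}{\epsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{fact}{Fact}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
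\theoremstyle{definition}
\newtheorem{definition}{Definition}

\begin{document}

\title{Discrete Memoryless and Gelfand-Pinsker Channels:\\ The Reliability Function Is Not Computable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the reliability function of a discrete memoryless channel (DMC) cannot be
computed to within any additive constant, even when all transition probabilities are positive
rational numbers. Nor does any computable sequence of upper bounds converge to it. For the
Gelfand-Pinsker channel whose state is one fair bit, the same holds at every fixed positive
rate, and also in the limit of zero rate, where a DMC has a classical formula. The main tool
is a lemma on the rate of codes that are separated by an additive distance whose terms have
{\em both signs}. It reduces to this packing problem a question about permutations that was
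proved undecidable in the refutation of the Aldous-Lyons conjecture. The lemma also shows that
the mismatch capacity is not computable.
\end{abstract}

\section{Introduction}
The {\it reliability function} $E(R)$ of a channel is the best exponent with which the error
probability of codes of rate $R$ can decay in the block length. For a discrete memoryless
channel (DMC) it is known between the critical rate and capacity, and in the limit of zero rate
\cite{Gal65,SGB67}. Finding it at the remaining rates has been open since the 1960s. The
question also arises for the Gelfand-Pinsker channel \cite{GelPin80}, whose law depends on an
independent and identically distributed (i.i.d.) state sequence that the transmitter alone
knows in advance. For this model, lower bounds appear in \cite{MouWan07,TamMer22}, and Tyagi
and Narayan \cite{TyaNar09} obtained an upper bound from a strong converse. In both models one
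would like computable upper and lower bounds that meet.

We prove that there are no such bounds. First, already for a DMC without states, no algorithm
approximates $E(R)$ to within a constant. Second, once there is a binary state, this is so even
at zero rate. The channels have positive rational entries, so that their zero-error capacity
is zero and their description is finite. Both results come from one construction. Each
coordinate of a codeword holds a symbol of its own and displays copies of the symbols of a few
other coordinates. The own symbol enters the distance between codewords with a plus sign, and
the copies enter with minus signs. If the copies are routed by permutations that obey a
prescribed local rule, everything cancels, for every pair of codewords. We show that a large
code has essentially no other way to avoid a negative total. Whether such permutations exist is
undecidable, by the work of Bowen, Chapman, Lubotzky and Vidick \cite{BCLV24,BCV24}.

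The closest earlier work is by Boche and Deppe \cite{BocDep22}. They prove noncomputability
statements for $E(R)$ when the channel is specified by computable {\it real} numbers. Their
conclusion applies equally to the sphere packing bound, and so does not rule out a single-letter
formula. Undecidability is also known for channels with memory \cite{ElkPer18} and for network
coding \cite{Li23}, and a recent preprint on quantum capacity \cite{QC26} also draws on
\cite{BCLV24,BCV24}. Our proofs use several known ideas: pairing coordinates so that their
effects offset each other, as for a graph and its complement in \cite{Alo98}; testing for
dictator functions by noise stability \cite{FKN02,ODo14}; passing to a subset without popular
values, as in \cite{ALWZ21}; Plotkin's averaging argument; and the blowing-up lemma in Marton's
form \cite{Mar86}.

\section{Preliminaries}
Logarithms are to the base $2$, and $[n]=\{1,\dots,n\}$. For a function $q$ of two letters we
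write $q^n(\bv,\bv')=\sum_{i=1}^n q(v_i,v_i')$.

A Gelfand-Pinsker channel consists of a stochastic matrix $W:\cX\times\cS\to\cY$ on finite
alphabets and a probability mass function (pmf) $P_S$ for the i.i.d. states. A DMC is the case
$|\cS|=1$. We call the channel {\it positive} if every entry of $W$ is a positive rational number.
An $(M,n)$-code has an encoder $f:[M]\times\cS^n\to\cX^n$ and a decoder $\phi:\cY^n\to[M]$.
Its rate is $(1/n)\log M$ and its error probability is
\begin{align}\nonumber
e(f,\phi)=\max_{m\in[M]}\sum_{\bs\in\cS^n}P_S^n(\bs)\,W^n\big(\{\by:\phi(\by)\neq m\}\mid f(m,\bs),\bs\big).
\end{align}

\begin{definition}
For $R>0$, $E(R)$ is the supremum of the numbers $E$ with the following property: for each
$\delta>0$ and all large $n$, some code has rate above $R-\delta$ and
$e(f,\phi)\leq 2^{-n(E-\delta)}$. We write $E(0^+)=\lim_{R\downarrow0}E(R)$.
\end{definition}
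Average error probability gives the same function, as is seen by discarding half of the messages.

\begin{definition}
An algorithm {\it lists} a number $\hat E$ if it prints a nonempty, finite or infinite,
sequence of rational numbers whose infimum is $\hat E$.
\end{definition}
An algorithm that halts with a rational answer lists that answer. A computable sequence of upper
bounds lists its best value.

Next we describe the undecidable problem. Let $\mathbb F$ be a finitely generated free group
with identity $\id$.
\begin{definition}
A {\it test} is a pair $\cT=(K,\cA)$. Here $K\subset\mathbb F$ is a finite set that contains
$\id$, the generators, their inverses, and all suffixes of its reduced words, and $\cA$ is a
nonempty family of subsets of $K$, each containing $\id$. When $\mathbb F$ acts on a finite set,
a point $p$ {\it passes} if $\{w\in K: wp=p\}\in\cA$. The {\it value} $\val(\cT)$ is the
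supremum, over all actions on nonempty finite sets, of the fraction of points that pass.
\end{definition}

\begin{fact}[\cite{BCLV24} and {\cite[Theorem 1.1]{BCV24}}]
There is an algorithm that maps a Turing machine to a test $\cT$ such that $\val(\cT)=1$ if the
machine halts, and $\val(\cT)<1$ if it does not.
\end{fact}
In those papers the statement concerns the sofic value of a {\it subgroup test}. This is a pmf
on finitely many challenges, each of which inspects finitely many words for membership in the
stabilizer of a uniformly random point. To obtain our form, let $K$ contain all these words, and
let $\cA$ consist of the subsets that contain $\id$ and meet every challenge of positive
probability. Then $\val(\cT)=1$ exactly when the sofic value is $1$. (If no subset qualifies,
take $\cA=\{\{\id,g\}\}$ for a generator $g$; this test has value $0$.)

Finally, we collect three standard tools. Let $S$ be uniform on $\{\pm1\}^N$ and let $V$ be a
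finite-valued random variable (rv) jointly distributed with $S$. For a real function $F$ of $V$
and $T\subseteq[N]$, put $\hat F(T)=\EE[F\prod_{j\in T}S_j]$. Then
$\sum_T\hat F(T)^2\leq\EE F^2$. Given $\rho\in[-1,1]^N$, the {\it $\rho$-copy} $(S',V')$ is
formed as follows. Multiply the $S_j$ by independent signs with means $\rho_j$ to get $S'$, and
then draw $V'$ afresh from $P_{V\mid S}(\cdot\mid S')$. The copy has the same law as $(S,V)$, and
with $F'=F(V')$,
\begin{align}\label{e_four}
\EE[FF']=\sum_{T}\hat F(T)^2\prod_{j\in T}\rho_j .
\end{align}

{\it Hypercontractivity} \cite[Chapter 9]{ODo14}. For a function $g$ of $S$ and $0\leq r\leq1$,
\begin{align}\label{e_hyp}
\sum_T r^{|T|}\hat g(T)^2\leq\|g\|_{1+r}^2 .
\end{align}
If $g$ has degree at most $2$, then $\|g\|_4\leq3\|g\|_2$, and so $\|g\|_2\leq9\|g\|_1$ by
H\"older's inequality.

{\it Marton's inequality} \cite{Mar86}. A $\{\pm1\}^N$-valued rv $X$ with $H(X)\geq(1-t)N$ can be
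coupled with a uniform $S$ so that $\sum_j\PP(X_j\neq S_j)\leq N\sqrt{t/2}$.

{\it Gilbert's bound.} For $0<b<1$ and every $n$, an alphabet of size $t$ carries a code of length
$n$, minimum Hamming distance at least $bn$, and rate at least $(1-b)\log t-1$.

\section{Statement of Results}
For the channels that we construct, the error probability is governed by the closest pair of
codewords in an additive distance. The essential problem is therefore one of packing, and the
following key lemma addresses it. Let $Q$ be a symmetric function on $\cV\times\cV$ with
$Q(v,v)=0$; it may take negative values. Say that $\cC\subseteq\cV^n$ is {\it $Q$-separated} if
$Q^n(\bv,\bv')>0$ for all distinct $\bv,\bv'\in\cC$.

\begin{lemma}\label{l_key}
From a test $\cT$, a rational $\delta\in(0,1]$ and a positive integer $L$, one can compute a
finite set $\cV$, a symmetric function $Q:\cV\times\cV\to\mathbb Q$ with zero diagonal, and
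rationals $R_0,\ep>0$ such that the following hold.
\begin{itemize}
\item[(a)] If $\val(\cT)=1$, then for all large $n$ there is a set $\cC\subseteq\cV^n$ with
$|\cC|\geq2^{n(R_0+L)}$ and $Q^n(\bv,\bv')\geq\ep n$ for all distinct $\bv,\bv'\in\cC$.
\item[(b)] If $\val(\cT)\leq1-\delta$, then for every $n$, every $Q$-separated set
$\cC\subseteq\cV^n$ has $|\cC|\leq2^{nR_0}$.
\end{itemize}
\end{lemma}

The lemma and its method of proof give our two main results.

\begin{theorem}\label{t_dmc}
{\it (Channels without states)} Fix a positive integer $L$. There is no algorithm that, given a
positive DMC and a rational $R>0$, lists a number $\hat E$ with
\begin{align}\nonumber
E(R+L)-L\leq\hat E\leq E(R)+L .
\end{align}
In particular, $E(R)$ cannot be computed to within any additive constant.
\end{theorem}

\begin{theorem}\label{t_gp}
{\it (Gelfand-Pinsker channels, down to zero rate)} Fix positive integers $L$ and $R_1$. There
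is no algorithm that, given a positive Gelfand-Pinsker channel with $P_S$ uniform on $\{\pm1\}$,
lists a number $\hat E$ with
\begin{align}\nonumber
E(R_1)-L\leq\hat E\leq E(0^+)+L .
\end{align}
In particular, neither $E(0^+)$ nor $E(R)$ at any fixed $R>0$ can be computed to within any
additive constant.
\end{theorem}

The lemma also bears on another old problem. Given a metric $q$ on $\cX\times\cY$, a mismatched
decoder outputs the message whose codeword $\bx$ minimizes $q^n(\bx,\by)$, a tie counting as an
error. The supremum of the rates achievable with this decoder is the {\it mismatch capacity}
\cite{CsiNar95}.

\begin{corollary}\label{c_mis}
The mismatch capacity cannot be computed to within any additive constant, even for noiseless
channels and symmetric rational metrics.
\end{corollary}

\begin{remark}
Theorem \ref{t_dmc} excludes every formula for $E(R)$ that can be evaluated numerically. This
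covers maxima and minima of computable continuous functions over pmfs on alphabets of computably
bounded size. It also shows that no hierarchy of computable converses, such as linear or
semidefinite programming bounds, converges to $E(R)$ for all channels. The slack in $R$ shows that
possible discontinuities of $E$ play no role. Expressions with a limit over block lengths, or with
auxiliary alphabets of unbounded size, are not excluded.
\end{remark}
\begin{remark}
For a positive DMC, $E(0^+)$ is the maximum over input pmfs of the mean Bhattacharyya distance
between two independent inputs \cite{SGB67}. By Theorem \ref{t_gp}, this formula has no
counterpart when the transmitter knows one bit of state per letter noncausally.
\end{remark}
\begin{remark}
The input and output alphabets grow with the test, and in Theorem \ref{t_dmc} so does the rate.
We make no claim about any particular small channel, such as the binary symmetric channel. We also
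do not settle whether the zero-error capacity of a DMC is computable.
\end{remark}

\section{Proofs of Results}
We first describe the construction and prove the auxiliary Lemma \ref{l_core}, which is shared
by the two models. The proofs of Lemma \ref{l_key}, Theorems \ref{t_dmc} and \ref{t_gp}, and
Corollary \ref{c_mis} follow.

\vspace{0.1in}
\noindent{\it Labels and terms.}
Fix a test $\cT=(K,\cA)$, and put $k=|K|$ and $\Gamma=k^2$. The elements of $[\Gamma]$ are
{\it colors}. A {\it label} is a map $\gamma:K\to[\Gamma]$. It is {\it admissible} if
$\{w:\gamma(w)=\gamma(\id)\}\in\cA$; admissible labels exist. Let $\cR$ be the set of pairs
$r=(g,w)$ in which $g$ is a generator or the inverse of one, $w\in K$ and $gw\in K$.

Number the pairs $(w,c)\in K\times[\Gamma]$ as $\iota(w,c)=1,\dots,k\Gamma$. With
$\alpha_0=(k+1)^{k\Gamma+1}$, set
\begin{align}\nonumber
\alpha(w,c)=\alpha_0+(k+1)^{\iota(w,c)},\qquad \beta(c)=\sum_{w\in K}\alpha(w,c).
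\end{align}
These numbers have a uniqueness property:
\begin{itemize}
\item[(U)] If a sum of numbers $\alpha(\cdot,\cdot)$, with repetitions allowed, equals $\beta(c)$,
then its summands are the $\alpha(w,c)$, $w\in K$, each taken once.
\end{itemize}
Indeed, $\beta(c)$ lies strictly between $k\alpha_0$ and $(k+1)\alpha_0$, which forces exactly $k$
summands. Then (U) is the uniqueness of expansions to the base $k+1$. Also let $\mu(r,c)$, for
$(r,c)\in\cR\times[\Gamma]$, be distinct powers of $2$.

Let $A$ be a positive integer, to be chosen in Lemma \ref{l_core}. To each label $\gamma$ we
attach a list of {\it terms} $(a,J)$, where $a$ is an integer and $J$ is a set of one or two colors:
\begin{itemize}
\item[(T1)] $a=A\beta(\gamma(\id))$ and $J=\{\gamma(\id)\}$;
\item[(T2)] $a=-A\alpha(w,\gamma(w))$ and $J=\{\gamma(w)\}$, for each $w\in K$;
\item[(T3)] $a=\mu(r,\gamma(\id))$ and $J=\{\gamma(\id),\gamma(g)\}$, for each $r=(g,w)\in\cR$ with
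$\gamma(g)\neq\gamma(\id)$;
\item[(T4)] $a=-\mu(r,\gamma(w))$ and $J=\{\gamma(w),\gamma(gw)\}$, for each $r=(g,w)\in\cR$ with
$\gamma(gw)\neq\gamma(w)$.
\end{itemize}
Let $B$ be the maximum over labels of $2\sum|a|$, the sum being over all terms. Let $B_2$ be the same
quantity for the terms (T3) and (T4) only; it does not depend on $A$.

\vspace{0.1in}
\noindent{\it Cancellation.}
Suppose that $\mathbb F$ acts on $[n]$. Each point shares a set $Kp=\{wp:w\in K\}$ with at most
$k(k-1)$ other points. So we can color the points greedily in such a way that, within each set $Kp$,
distinct points have distinct colors. Let $\gamma_p(w)$ be the color of $wp$. Then $\gamma_p$ is
admissible exactly when $p$ passes. For a term $(a,J)$ of $\gamma_p$, let $J_p$ be the set of points of
$Kp$ with colors in $J$. For every function $\varphi$ on subsets of $[n]$,
\begin{align}\label{e_cancel}
\sum_{p=1}^n\ \sum_{(a,J)\text{ of }\gamma_p}a\,\varphi(J_p)=0 .
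\end{align}
To see this, fix a point $j$. Its term (T1) cancels the terms (T2) indexed by $w$ at the points
$w^{-1}j$, $w\in K$; all of these have $J_p=\{j\}$. For $r=(g,w)$, the term (T3) at $j$ and the term
(T4) at $w^{-1}j$ are present exactly when $gj\neq j$. Both then have $J_p=\{j,gj\}$, and their
coefficients are opposite.

If $\val(\cT)=1$, then for all large $n$ there is an action on $[n]$ in which the fraction of failing
points is below any prescribed positive number. It suffices to take disjoint copies of one good action
and to add a bounded number of fixed points.

\vspace{0.1in}
\noindent{\it A converse to cancellation.}
A {\it system} of size $N$ consists of the following:
\begin{itemize}
\item admissible labels $\gamma_1,\dots,\gamma_N$, for which we write $c_i=\gamma_i(\id)$;
\item a uniform $S\in\{\pm1\}^N$, and a rv $V$ jointly distributed with it;
\item $\{\pm1\}$-valued functions $Z_{i,c}$ of $V$, for $i\in[N]$ and $c\in[\Gamma]$;
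\item a choice of some of the almost surely constant $Z_{i,c}$, which are called {\it silent}.
\end{itemize}
For $u\in\{\pm1\}^N$, form the $\rho$-copy with
\begin{align}\label{e_rho}
\rho_j=-\frac12+\frac{u_j}{4},\qquad j\in[N],
\end{align}
and define
\begin{align}\nonumber
\Psi(u)=\sum_{i=1}^N\ \sum_{(a,J)\text{ of }\gamma_i}a\,
\Big(\EE\prod_{c\in J}Z_{i,c}Z'_{i,c}-\big(-\tfrac12\big)^{|J|}\Big),
\end{align}
where every term that involves a silent variable is omitted.

\begin{lemma}\label{l_core}
From $\cT$ and a rational $\delta\in(0,1]$ one can compute an integer $A\geq4B_2$ and rationals
$\xi,\eta\in(0,1)$ with the following property. If $\val(\cT)\leq1-\delta$, then every system with
$\sum_i\PP(Z_{i,c_i}\neq S_i)\leq\xi N$ has a $u$ for which $\Psi(u)\leq-\eta N$.
\end{lemma}

\begin{proof}
Below, $C$ denotes a positive integer that is computable from $\cT$ alone and may increase from line
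to line. It does not depend on $A$, $\xi$, $\delta$ or the system. Write $\Psi=A\Psi_1+\Psi_2$, where
$A\Psi_1$ collects the terms (T1), (T2) and $\Psi_2$ collects the terms (T3), (T4). Put
$\xi_i=\PP(Z_{i,c_i}\neq S_i)$.

{\it Step 1: the terms with one color.}
A {\it slot} is a pair $\sigma=(i,w)\in[N]\times K$ for which $Z_\sigma:=Z_{i,\gamma_i(w)}$ is not
silent. Let
\begin{align}\nonumber
\alpha_\sigma=\alpha(w,\gamma_i(w)),\qquad m_\sigma(j)=\hat Z_\sigma(\{j\})^2,\qquad
\ell_\sigma=1-\sum_jm_\sigma(j)\geq0 .
\end{align}
All $\rho_j$ lie in $[-3/4,0)$. Hence $\prod_{j\in T}\rho_j\geq-27/64$ whenever $|T|\neq1$, and
(\ref{e_four}) gives
\begin{align}\nonumber
\EE[Z_\sigma Z_\sigma']+\frac12\ \geq\ \frac14\sum_jm_\sigma(j)u_j+\frac{\ell_\sigma}{2}-\frac{27}{64}\ell_\sigma
\ \geq\ \frac14\sum_jm_\sigma(j)u_j+\frac{\ell_\sigma}{16}.
\end{align}
Next, $\EE[Z_{i,c_i}Z'_{i,c_i}]\leq\rho_i+4\xi_i$. So the term (T1) at $i$ contributes at most
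$\beta(c_i)(u_i/4+4\xi_i)$ to $\Psi_1$. This bound also holds when the term is omitted, for then
$\xi_i=1/2$. With $b_j=\beta(c_j)-\sum_\sigma\alpha_\sigma m_\sigma(j)$, we obtain
\begin{align}\label{e_psi1}
\Psi_1(u)\leq\frac14\sum_jb_ju_j-\frac1{16}\sum_\sigma\alpha_\sigma\ell_\sigma+C\xi N .
\end{align}
Define
\begin{align}\nonumber
\Delta=\sum_j|b_j|+\sum_\sigma\alpha_\sigma\ell_\sigma .
\end{align}
Choosing $u$ so that $b_ju_j=-|b_j|$ for all $j$, and using $|\Psi_2|\leq B_2N$, we get
\begin{align}\label{e_first}
\min_u\Psi(u)\leq-\frac{A\Delta}{16}+CN+CA\xi N .
\end{align}

{\it Step 2: permutations.}
We claim that every slot satisfies
\begin{align}\label{e_fkn}
\max_jm_\sigma(j)\geq1-164\,\ell_\sigma .
\end{align}
This is the theorem of \cite{FKN02}, and we include the short argument. Let
$G=\sum_j\hat Z_\sigma(\{j\})S_j$. Then $\EE(G-Z_\sigma)^2=\ell_\sigma$, and so
$\|G^2-1\|_1\leq\|G-Z_\sigma\|_2\|G+Z_\sigma\|_2\leq2\sqrt{\ell_\sigma}$. Since $G^2-1$ has degree at
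most $2$,
\begin{align}\nonumber
2\Big((1-\ell_\sigma)^2-\sum_jm_\sigma(j)^2\Big)=\mathrm{Var}(G^2)\leq\|G^2-1\|_2^2\leq324\,\ell_\sigma .
\end{align}
As $\max_jm_\sigma(j)\geq\sum_jm_\sigma(j)^2$, the claim follows.

Say that $\sigma$ {\it points to} the least index $j$ that maximizes $m_\sigma(j)$. This index depends
only on the variable $Z_\sigma$. Let $b_j^*$ be $\beta(c_j)$ minus the sum of $\alpha_\sigma$ over the
slots that point to $j$; it is an integer. By (\ref{e_fkn}),
$\sum_j|b_j^*-b_j|\leq328\sum_\sigma\alpha_\sigma\ell_\sigma$. Call $j$ {\it balanced} if $b_j^*=0$ and
$\xi_j<1/8$. The number $N_1$ of unbalanced indices satisfies
\begin{align}\label{e_n1}
N_1\leq328\Delta+8\xi N .
\end{align}

Let $j$ be balanced. By (U), for each $w\in K$ exactly one slot of the form $(i,w)$ points to $j$, and it
has $\gamma_i(w)=c_j$. Set $\pi_w(i)=j$. This defines an injective partial map, which we extend to a
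permutation $\pi_w$ of $[N]$. Also, $\xi_j<1/8$ implies that $(j,\id)$ is a slot with
$m_{(j,\id)}(j)>1/2$. Hence $\pi_\id(j)=j$ for balanced $j$.

Call $i$ {\it regular} if $\pi_w(i)$ is balanced for all $w\in K$. At most $kN_1$ indices are not
regular. For regular $i$, every $(i,w)$ is a slot and points to $\pi_w(i)$. Therefore, for all
$w,w'\in K$,
\begin{align}\label{e_reg}
\pi_\id(i)=i,\qquad c_{\pi_w(i)}=\gamma_i(w),\qquad
\pi_w(i)=\pi_{w'}(i)\iff\gamma_i(w)=\gamma_i(w').
\end{align}

{\it Step 3: the terms with two colors.}
Consider a term (T3) or (T4) at a regular $i$. Its colors belong to two slots $\sigma,\sigma'$, which
point to indices $j,j'$ with $c_j\neq c_{j'}$. We say that the term {\it lies on} the pair $\{j,j'\}$. By
(\ref{e_fkn}), for a suitable sign, $Z_\sigma\neq\pm S_j$ with probability at most $82\ell_\sigma$, and
likewise for $\sigma'$. So
\begin{align}\nonumber
\big|\EE[Z_\sigma Z_{\sigma'}Z'_\sigma Z'_{\sigma'}]-\rho_j\rho_{j'}\big|\leq328(\ell_\sigma+\ell_{\sigma'}).
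\end{align}
Let $a_{jj'}$ be the sum of the coefficients of all such terms that lie on $\{j,j'\}$. The terms at
indices that are not regular contribute at most $B_2kN_1$ in total. Evaluating $\rho_j\rho_{j'}-1/4$
from (\ref{e_rho}), we find
\begin{align}\label{e_psi2}
\Psi_2(u)\leq\sum_{\{j,j'\}}a_{jj'}\Big(\frac{u_ju_{j'}}{16}-\frac{u_j+u_{j'}}{8}\Big)+C(\Delta+\xi N).
\end{align}

Let $N_2$ be the number of pairs with $a_{jj'}\neq0$. Every such pair has the form
$\{\pi_w(i),\pi_{w'}(i)\}$, so each index belongs to at most $k^2$ of them. Hence we can select at least
$N_2/(2k^2)$ of these pairs that are mutually disjoint. Draw $u$ uniformly at random subject to
$u_ju_{j'}=-\mathrm{sign}(a_{jj'})$ on the selected pairs. Each $u_j$ has mean zero, and so has
$u_ju_{j'}$ on every pair that was not selected. The $a_{jj'}$ are integers, so averaging
(\ref{e_psi1}) and (\ref{e_psi2}) over $u$ yields
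\begin{align}\label{e_second}
\min_u\Psi(u)\leq-\frac{N_2}{32k^2}+C\Delta+CA\xi N .
\end{align}

{\it Step 4: an action of $\mathbb F$.}
Fix a pair $\{j,j'\}$ with $c_j\neq c_{j'}$, and fix $r=(g,w)\in\cR$. By (\ref{e_reg}), a term (T3) with
coefficient $\mu(r,c_j)$ that lies on this pair can only be at the index $j$. A term (T4) with
coefficient $-\mu(r,c_j)$ that lies on it can only be at $\pi_w^{-1}(j)$. The same holds with $j$ and
$j'$ exchanged, and no other coefficients occur. Thus $a_{jj'}$ is a combination of distinct powers of
$2$ with multipliers in $\{-1,0,1\}$, and it vanishes only if all the multipliers do.

Now suppose that $i$ and $j=\pi_w(i)$ are regular and that $\pi_g(j)\neq\pi_{gw}(i)$. One of these two
indices, say $j'$, differs from $j$, and $c_{j'}\neq c_j$ by (\ref{e_reg}). The multiplier of
$\mu(r,c_j)$ in $a_{jj'}$ is
\begin{align}\nonumber
\mathbf 1(\pi_g(j)=j')-\mathbf 1(\pi_{gw}(i)=j')=\pm1 .
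\end{align}
Hence $j$ belongs to one of the $N_2$ pairs. Let $\dist$ count the indices at which two permutations
differ; it is invariant under composition on either side. With $N_3=2kN_1+2N_2$, we have shown that
\begin{align}\nonumber
\dist(\pi_g\pi_w,\pi_{gw})\leq N_3\quad\text{for }(g,w)\in\cR,\qquad \dist(\pi_\id,\mathrm{identity})\leq N_3 .
\end{align}

Let $\mathbb F$ act on $[N]$ with each generator $g$ acting as $\pi_g$. Since $(g,g^{-1})\in\cR$, we have
$\dist(\pi_g^{-1},\pi_{g^{-1}})\leq2N_3$. By induction along suffixes, a reduced word $w\in K$ of length
$l$ acts within distance $(3l+1)N_3\leq3kN_3$ of $\pi_w$. So all but $kN_1+3k^2N_3$ indices $i$ are
regular and satisfy $wi=\pi_w(i)$ for every $w\in K$. For such an $i$, (\ref{e_reg}) gives
$\{w:wi=i\}=\{w:\gamma_i(w)=\gamma_i(\id)\}\in\cA$, which means that $i$ passes. As
$\val(\cT)\leq1-\delta$, it follows with (\ref{e_n1}) that
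\begin{align}\nonumber
\delta N\leq kN_1+3k^2N_3\leq C(N_2+\Delta+\xi N).
\end{align}
Substituting in (\ref{e_second}),
\begin{align}\label{e_third}
\min_u\Psi(u)\leq-\frac{\delta N}{C}+C\Delta+CA\xi N .
\end{align}

Finally, fix one value of $C$ for which both (\ref{e_first}) and (\ref{e_third}) hold. Take
$\eta=\delta/(4C)$, an integer $A\geq\max\{4B_2,\,8C(C+2)/\eta\}$, and $\xi=\eta/(CA)$. If
$\Delta\leq2\eta N/C$, the right side of (\ref{e_third}) is at most $-\eta N$. Otherwise, the right side
of (\ref{e_first}) is at most $-\eta N$.
\end{proof}

\vspace{0.1in}
\begin{proof}[Proof of Lemma \ref{l_key}]
Take $A,\xi,\eta$ from Lemma \ref{l_core}. Choose, in this order, a rational $\theta\in(0,1/6]$ with
$2B\theta^{1/7}\leq\eta/4$, an integer $\Lambda\geq k\log\Gamma+\Gamma\log(1/\theta)$, the number
$\kappa=\xi^2$, and an integer $D\geq2\max\{\Lambda,L+1\}/\kappa$. Put
\begin{align}\nonumber
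R_0=(1-\kappa)D,\qquad \ep=\eta\kappa/8 .
\end{align}
A letter of $\cV$ is a pair $v=(\gamma,z)$, where $\gamma$ is an admissible label and
$z=(z_c)_{c\in[\Gamma]}$ has entries $z_c=(z_c^1,\dots,z_c^D)\in\{\pm1\}^D$. We call
$x(v)=z_{\gamma(\id)}$ the {\it own symbol} of $v$. For a set $J$ of one or two colors, let
\begin{align}\nonumber
h_J(z,z')=\mathbf 1(z_c\neq z_c'\text{ for all }c\in J)\,
\Big(\frac1D\sum_{d=1}^D\prod_{c\in J}z_c^d\,{z'}_{\!c}^{\,d}-\big(-\tfrac12\big)^{|J|}\Big),
\end{align}
so that $|h_J|\leq2$. Set $Q(v,v')=0$ if the labels of $v$ and $v'$ differ. If both are $\gamma$, set
\begin{align}\label{e_Q}
Q(v,v')=\sum_{(a,J)\text{ of }\gamma}a\,h_J(z,z')+\frac\eta2\,\mathbf 1\big(x(v)\neq x(v')\big).
\end{align}
This $Q$ is symmetric and rational, and has zero diagonal.

{\it Part (a).}
For large $n$, take an action on $[n]$ with at most $\ep n/(2B)$ failing points, and color it as above.
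To $\bx\in(\{\pm1\}^D)^n$ associate the word whose letter at $p$ has label $\gamma_p$ and entries
$z_{\gamma_p(w)}=x_{wp}$, $w\in K$. The entries of unused colors are given a fixed value. For two
sequences $\bx,\bx'$, the value of $h_J$ at $p$ depends only on the set $J_p$. By (\ref{e_cancel}), the
sums over terms in (\ref{e_Q}) therefore add up to zero over $p\in[n]$.

The labels at failing points are not admissible. At each such point, substitute a fixed admissible label
and set all entries equal to $x_p$. Each substitution changes the total by at most $2B$. The resulting
words $\bv,\bv'\in\cV^n$ have own symbols $\bx,\bx'$, and
\begin{align}\nonumber
Q^n(\bv,\bv')\geq\frac\eta2\,\big|\{p:x_p\neq x_p'\}\big|-\ep n .
\end{align}
Let $\bx$ range over a Gilbert code with $b=\kappa/2$. The right side is then at least $\ep n$ for
distinct words, and the rate is at least $(1-\kappa/2)D-1\geq R_0+L$.

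{\it Part (b).}
Call a nonempty set $\cC'\subseteq\cV^n$ {\it reduced} if all its words have the same labels
$\gamma_1,\dots,\gamma_n$ and, for each $(i,c)$, the entry $z_{i,c}$ is either constant on $\cC'$ or
takes each of its values on less than a fraction $\theta$ of $\cC'$. Every nonempty $\cC$ has a reduced
subset with
\begin{align}\label{e_red}
|\cC'|\geq2^{-\Lambda n}|\cC| .
\end{align}
To find one, keep the words with the most common sequence of labels. Then, as long as some nonconstant
entry takes one value on at least a fraction $\theta$ of the remaining words, keep only those words. Each
of the $\Gamma n$ entries is treated at most once, which gives (\ref{e_red}).

We show first that {\it a $Q$-separated set whose words all have the same sequence of own symbols has at
most $2^{\Lambda n}$ elements.} Let $\cC'$ be a reduced subset as in (\ref{e_red}), and let $V,V'$ be
independent and uniform on $\cC'$. Consider a coordinate $i$. Any term that involves a constant entry
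vanishes. In particular, (T1) and the last summand of (\ref{e_Q}) vanish. For a nonconstant entry
$z_{i,c}$, the mean inner product of the two independent samples is nonnegative, and they coincide with
probability less than $\theta$. So
\begin{align}\nonumber
\EE h_{\{c\}}\geq\frac12-\frac32\,\theta\geq\frac14 .
\end{align}
If all entries with colors in $\gamma_i(K)$ are constant, the coordinate contributes $0$ to
$\EE Q^n(V,V')$. Otherwise the terms (T2) contribute at most $-A/4$, and the terms (T3), (T4) at most
$B_2\leq A/4$. Hence $\EE Q^n(V,V')\leq0$. Since $\cC'$ is $Q$-separated, this forces $|\cC'|=1$, and the
assertion follows from (\ref{e_red}).

Now suppose that $\cC$ is $Q$-separated and $|\cC|>2^{nR_0}$. Let $V$ be uniform on a reduced subset
$\cC'$ as in (\ref{e_red}). Let $X\in\{\pm1\}^N$, with $N=Dn$, be the sequence of own symbols of $V$. By
the assertion just proved, $H(V\mid X)\leq\Lambda n$, and so
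\begin{align}\nonumber
H(X)\geq nR_0-2\Lambda n\geq(1-2\kappa)N .
\end{align}
By Marton's inequality, we can couple $V$ with a uniform $S\in\{\pm1\}^N$ so that
$\sum_j\PP(X_j\neq S_j)\leq\xi N$.

Form a system of size $N$, indexed by $(i,d)\in[n]\times[D]$. The index $(i,d)$ has label $\gamma_i$, and
its variables $Z_{(i,d),c}$ are the bits $z_{i,c}^d$ of $V$. Declare such a variable silent if the whole
entry $z_{i,c}$ is constant on $\cC'$. Lemma \ref{l_core} provides a $u$ with $\Psi(u)\leq-\eta Dn$. Let
$V'$ be the corresponding copy of $V$; it also takes values in $\cC'$.

Under this coupling, a nonconstant entry rarely coincides with its copy. For $y\in\{\pm1\}^D$, let
$g_y(S)=\PP(z_{i,c}=y\mid S)$. Then $0\leq g_y\leq1$ and $\EE g_y<\theta$. By (\ref{e_four}) and by
(\ref{e_hyp}) with $r=3/4$,
\begin{align}\nonumber
\PP(z_{i,c}=z'_{i,c})\leq\sum_y\|g_y\|_{7/4}^2\leq\sum_y(\EE g_y)^{8/7}\leq\theta^{1/7}.
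\end{align}
The terms that involve a constant entry vanish in $Q^n(V,V')$ and are omitted from $\Psi$. In the other
terms, removing the indicator from $h_J$ changes the mean by at most $2B\theta^{1/7}$ per coordinate in
total, and makes the sum of the means equal to $\Psi(u)/D$. Consequently,
\begin{align}\nonumber
\EE Q^n(V,V')\leq\frac{\Psi(u)}{D}+2B\theta^{1/7}n+\frac{\eta n}2\leq-\frac{\eta n}4<0 .
\end{align}
But $Q^n\geq0$ on $\cC\times\cC$. This contradiction proves (b).
\end{proof}

\vspace{0.1in}
The next lemma turns a distance into a channel. Let $P_S$ be uniform on $\cS$, let $\cU=\cX\times\cS$,
and let $\cY$ be the family of subsets of $\cU$ with one or two elements. For an encoder $f$, write
$\ba(m,\bs)\in\cU^n$ for the sequence formed by $f(m,\bs)$ and $\bs$.

\begin{lemma}\label{l_chan}
Let $d$ be a symmetric integer-valued function on $\cU\times\cU$ with $d\geq\log(2|\cY|)$. One can compute
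a positive channel $W:\cU\to\cY$ with the following properties.
\begin{itemize}
\item[(i)] For every code, all messages $m\neq m'$ and all $\bs,\bs'$,
\begin{align}\nonumber
2\,e(f,\phi)\geq|\cS|^{-n}\,2^{-d^n(\ba(m,\bs),\ba(m',\bs'))}.
\end{align}
\item[(ii)] Suppose that $\sum_{i:\,a_i\neq a_i'}d(a_i,a_i')\geq nd_0$ whenever $\ba=\ba(m,\bs)$ and
$\ba'=\ba(m',\bs')$ with $m\neq m'$. Then some decoder achieves
$e(f,\phi)\leq M\,(|\cS||\cY|)^n\,2^{-nd_0}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\bar d=\max d$. Put $W(\{a,a'\}\mid a)=2^{-d(a,a')}$ for $a'\neq a$, and $W(y\mid a)=2^{-2\bar d}$ if
$a\notin y$. The remaining probability, which is at least $1/2$, goes to $\{a\}$.

For all $a,a'$ we have $\sum_y\min\{W(y\mid a),W(y\mid a')\}\geq2^{-d(a,a')}$. Each $\by$ is an error for
$m$ or for $m'$. Hence $2e(f,\phi)\geq|\cS|^{-n}\sum_{\by}\min\{W^n(\by\mid\ba),W^n(\by\mid\ba')\}$, where
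$\ba=\ba(m,\bs)$ and $\ba'=\ba(m',\bs')$. This gives (i).

For $a\neq a'$, every $y\neq\{a,a'\}$ omits $a$ or $a'$. Therefore
$\sum_y\sqrt{W(y\mid a)W(y\mid a')}\leq|\cY|\,2^{-d(a,a')}$. Let the decoder output the message of a pair
$(m,\bs)$ that maximizes $W^n(\by\mid\ba(m,\bs))$. The Bhattacharyya bound, summed over the at most
$M|\cS|^n$ pairs with a wrong message, gives (ii).
\end{proof}

\vspace{0.1in}
\begin{proof}[Proof of Theorem \ref{t_dmc}]
Given $\cT$ and $\delta$, apply Lemma \ref{l_key} with $L+1$ in place of $L$, and put $R=R_0+1$. Let
$\bar Q$ be an integer with $\bar Q\geq\max\{\ep,\max|Q|\}$. Choose an integer $t$ with
$(\ep/(4\bar Q))\log t-1\geq R+L$. Take $|\cS|=1$ and $\cX=\cV\times[t]$; we call the second component of an
input its {\it tag}. Let $W$ be the DMC of Lemma \ref{l_chan} for
\begin{align}\nonumber
d\big((v,\tau),(v',\tau')\big)=\lambda\big(2\bar Q+Q(v,v')\big).
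\end{align}
Here $\lambda$ is a positive integer that makes $d$ integer-valued and satisfies
\begin{align}\nonumber
\lambda\bar Q\geq\log(2|\cY|),\qquad \lambda\ep/2\geq R+4L+\log|\cY| .
\end{align}

Suppose that $\val(\cT)\leq1-\delta$, and consider a code of rate above $R_0$. Two of its messages have
$\cV$-components with $Q^n\leq0$. Indeed, either two of these components coincide, or they form a set that
is too large to be $Q$-separated. By Lemma \ref{l_chan}(i),
\begin{align}\nonumber
E(R)\leq2\lambda\bar Q .
\end{align}

Suppose instead that $\val(\cT)=1$, and let $M=\lceil2^{n(R+L)}\rceil$. Give the messages distinct words
from Lemma \ref{l_key}(a), and distinct tag sequences from a Gilbert code with $b=1-\ep/(4\bar Q)$. Two
codewords then have $d^n\geq\lambda(2\bar Q+\ep)n$. They agree in at most $\ep n/(4\bar Q)$ coordinates,
and each of these accounts for $2\lambda\bar Q$. So Lemma \ref{l_chan}(ii) applies with
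$d_0=\lambda(2\bar Q+\ep/2)$, and
\begin{align}\nonumber
E(R+L)\geq d_0-(R+L)-\log|\cY|\geq2\lambda\bar Q+3L .
\end{align}

Assume that an algorithm as in the theorem exists. On the input $(W,R)$, it prints a number smaller than
$2\lambda\bar Q+2L$ if $\val(\cT)\leq1-\delta$, and it never does so if $\val(\cT)=1$. Given a Turing
machine, take its test $\cT$ from the Fact. Run the algorithm in parallel on the inputs constructed for
$\delta=1,1/2,1/3,\dots$, and stop as soon as one run prints a number below its threshold. This procedure
stops exactly when the machine does not halt. The halting problem would then be decidable, a
contradiction.
\end{proof}

\vspace{0.1in}
\begin{proof}[Proof of Theorem \ref{t_gp}]
The channel state now serves as the own symbol. Given $\cT$ and $\delta$, take $A$ and $\eta$ from Lemma
\ref{l_core}. Choose an integer $t$ with $(\eta/(152B))\log t-1\geq R_1$. An input is a triple
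$(\gamma,z,\tau)$, with $\gamma$ an admissible label, $z\in\{\pm1\}^\Gamma$ and $\tau\in[t]$. When it is
paired with a state $s\in\{\pm1\}$, let $\tilde z$ denote $z$ with its entry $z_{\gamma(\id)}$ replaced by
$s$. Define
\begin{align}\nonumber
q_\gamma(z,z')=\sum_{(a,J)\text{ of }\gamma}a\,\Big(\prod_{c\in J}z_cz_c'-\big(-\tfrac12\big)^{|J|}\Big),
\end{align}
so that $|q_\gamma|\leq B$. On $\cU\times\cU$, let $q=q_\gamma(\tilde z,\tilde z')$ if both labels equal
$\gamma$, and let $q=-17B$ if the labels differ. Let $W$ be the channel of Lemma \ref{l_chan} for
$d=\lambda(18B+q)$, where $\lambda$ is a multiple of $4$ with
\begin{align}\nonumber
\lambda B\geq\log(2|\cY|),\qquad \lambda\eta/4\geq R_1+2+\log|\cY|+3L .
\end{align}

Suppose that $\val(\cT)=1$. For large $n$, take an action on $[n]$ with at most $\eta n/(16B)$ failing
points. Given $\bs$, the encoder sends at $p$ the label $\gamma_p$ and the entries
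$z_{\gamma_p(w)}=s_{wp}$, $w\in K$, with $+1$ for the unused colors. At failing points it uses a fixed
admissible label instead. By (\ref{e_cancel}), $q^n\geq-\eta n/8$ for any two state sequences. The
message is carried by the tags, which form a Gilbert code with $b=1-\eta/(152B)$ and
$M=\lceil2^{nR_1}\rceil$ words. The coordinates with equal tags account for at most $\lambda\eta n/8$ of
$d^n$. So Lemma \ref{l_chan}(ii) applies with $d_0=\lambda(18B-\eta/4)$, and
\begin{align}\label{e_gplow}
E(R_1)\geq\lambda(18B-\eta/4)-R_1-1-\log|\cY|\geq E^*+3L,\qquad\text{where }E^*=\lambda(18B-\eta/2)+1 .
\end{align}

Suppose instead that $\val(\cT)\leq1-\delta$, and consider any code with $M\geq34B/\eta$. Let $m$ be a
uniform message, independent of the state sequence $S$, and put $V=(m,S)$. Let $G_i$ and $z_i$ be the
label and the vector of entries in the $i$th letter of $f(m,S)$, and let $\gamma_i$ be a most likely
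value of $G_i$. Let $Z_i=(Z_{i,c})_c$ be $z_i$ with the entry of color $\gamma_i(\id)$ replaced by $S_i$.
This is a system of size $n$ with no silent variables, and $Z_{i,c_i}=S_i$. By Lemma \ref{l_core}, there
is a copy $V'=(m',S')$, with $\rho$ as in (\ref{e_rho}), such that
\begin{align}\label{e_gp1}
\sum_i\EE\,q_{\gamma_i}(Z_i,Z_i')\leq-\eta n .
\end{align}
Here $m'$ is uniform and independent of $m$.

It remains to account for the labels being random. Let $\ba=\ba(m,S)$ and $\ba'=\ba(m',S')$. The
difference $q(a_i,a_i')-q_{\gamma_i}(Z_i,Z_i')$ is zero if $G_i=G_i'=\gamma_i$. It is at most $2B$ if
$G_i=G_i'\neq\gamma_i$, and at most $-16B$ if $G_i\neq G_i'$. For $\gamma\neq\gamma_i$, the probability
$p=\PP(G_i=\gamma)$ is at most $1/2$, and (\ref{e_four}) gives
$\PP(G_i=G_i'=\gamma)\leq p^2+\frac34(p-p^2)$. Hence $\PP(G_i=\gamma,\,G_i'\neq\gamma)\geq p/8$. Summing
over $\gamma$, we get $\PP(G_i\neq G_i')\geq\PP(G_i\neq\gamma_i)/8$. The difference therefore has
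nonpositive mean, and (\ref{e_gp1}) yields $\EE q^n(\ba,\ba')\leq-\eta n$.

The event $m=m'$ contributes at least $-17Bn/M\geq-\eta n/2$ to this mean. So there are messages
$m\neq m'$ and states $\bs,\bs'$ with $q^n(\ba(m,\bs),\ba(m',\bs'))\leq-\eta n/2$. By Lemma
\ref{l_chan}(i), $E(R)\leq E^*$ for every $R>0$, and hence $E(0^+)\leq E^*$.

In view of (\ref{e_gplow}), an algorithm as in the theorem would print a number smaller than $E^*+2L$ if
$\val(\cT)\leq1-\delta$, and would never do so if $\val(\cT)=1$. This is impossible, as at the end of the
proof of Theorem \ref{t_dmc}.
\end{proof}

\vspace{0.1in}
\begin{proof}[Proof of Corollary \ref{c_mis}]
Apply Lemma \ref{l_key} with $3L$ in place of $L$, and consider the noiseless channel on $\cV$ with the
metric $Q$. A message with codeword $\bv$ is decoded correctly exactly when $Q^n(\bv',\bv)>0$ for the
codeword $\bv'$ of every other message. So a $Q$-separated set is a code without errors. Conversely, in
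any code, the correctly decoded messages have distinct codewords that form a $Q$-separated set. The
mismatch capacity is therefore at least $R_0+3L$ if $\val(\cT)=1$, and at most $R_0$ if
$\val(\cT)\leq1-\delta$. An algorithm that approximates it to within $L$ would again decide the halting
problem.
\end{proof}

\end{document}
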